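# Stable closed geodesics and $L^\infty$ norms of Husimi distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when analytic continuations of Laplace eigenfunctions to a Grauert tube attain Zelditch's universal sup norm bound. On every closed real analytic Riemannian manifold, the bound can be attained only on linearly stable closed geodesics, and only by Gaussian beams. We give the sharp constant, and show that attaining the bound is equivalent to attaining Sogge's $L^p$ bounds below the critical exponent. Conversely, a stable closed geodesic always produces extremal quasimodes, and for a generic analytic metric it produces extremal eigenfunctions. Explicit examples show that genericity cannot be dropped.

---

Let $(M,g)$ be a closed real analytic Riemannian manifold of dimension $m=n+1\ge2$, with Laplacian $\Delta\ge0$. Fix a small $\tau>0$. An eigenfunction $u$, with $\Delta u=\lambda^2u$, has a holomorphic extension $u^{\mathbb C}$ to the Grauert tube $M_\tau$. Zelditch [Z] proved that
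$$\sup_{\partial M_\tau}|u^{\mathbb C}|\le C\lambda^{n/4}e^{\tau\lambda}\|u\|_{L^2(M)}.\tag{0.1}$$
Equivalently, the Husimi distribution $U=|u^{\mathbb C}|^2/\|u^{\mathbb C}\|^2_{L^2(\partial M_\tau)}$ is $O(\lambda^n)$.

His main result [Z, Theorem 0.7] assumes that all linear Poincaré maps are semi-simple. It concludes that a point at which (0.1) is attained lies on an elliptic closed geodesic. He conjectured that only Gaussian beams attain (0.1), and asked how the sup norm is related to defect measures and Kakeya–Nikodym norms. He also asked whether an elliptic closed geodesic forces the existence of extremal eigenfunctions [Z, Remark 0.8]. This article addresses all of these questions, with no semi-simplicity assumption.

We identify $\partial M_\tau$ with the unit tangent bundle by $(x,e)\mapsto\exp_x(-i\tau e)$, and write $G^s$ for the geodesic flow. Closed geodesics are prime orbits of $G^s$. A closed geodesic $\gamma$ is **stable** if the powers of its linear Poincaré map $S_\gamma$ are bounded. This means that $S_\gamma$ is diagonalizable with eigenvalues $e^{\pm i\alpha_1},\dots,e^{\pm i\alpha_n}$, where the $\alpha_j$ are real. It is **non-resonant** if, in addition, $\alpha_1,\dots,\alpha_n,2\pi$ are rationally independent.

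A bounded sequence $u_j\in L^2(M)$ is **narrow**, with frequencies $\lambda_j\to\infty$, if $u_j$ lies in the spectral subspace of $\sqrt\Delta$ for $[\lambda_j-\delta_j,\lambda_j+\delta_j]$, where $\delta_j\to0$. Eigenfunctions are the case $\delta_j=0$. For $u$ of frequency $\lambda$, put
$$H_u(\zeta)=\kappa(\zeta)^{-1}\lambda^{-n/2}e^{-2\tau\lambda}|u^{\mathbb C}(\zeta)|^2 .$$
Here $\kappa$ is the positive continuous function on $\partial M_\tau$ defined in (2.4). By (2.1), $U\asymp\lambda^nH_u$ when $\|u\|=1$. Thus a normalized sequence attains (0.1) exactly when $\sup H_{u_j}\not\to0$.

**Theorem 0.1.** *Let $u_j$ be a normalized narrow sequence and let $\zeta_j\to\zeta$ in $\partial M_\tau$. Then $H_{u_j}(\zeta_j)\to0$ unless $\zeta$ lies on a stable closed geodesic $\gamma$. In that case, if $\gamma$ has length $L$ and $u_j$ has defect measure $\mu$, then*
$$\limsup H_{u_j}(\zeta_j)\le\mu(\gamma)/L .$$
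*In particular $\limsup\,\sup_{\partial M_\tau}H_{u_j}\le1/\ell$, where $\ell\in(0,\infty]$ is the infimum of the lengths of the stable closed geodesics. Equality holds for a sequence of eigenfunctions of the round sphere.*

### 0.1. Background and precise statement of results

Write $h=1/\lambda$. An orthonormal frame $F=(x;e_0,\dots,e_n)$ determines the geodesic $\gamma(s)=\exp_x se_0$, its parallel frame $F(s)$, and the Fermi map $\Gamma_F(s,y)=\exp_{\gamma(s)}\sum_{i\ge1} y_ie_i(s)$. We say that $F$ lies over the point $(x,e_0)$ of $\partial M_\tau$.

Fix $r_0$ so small that every $\Gamma_F$ is an embedding on $\{|s|,|y|\le r_0\}$. Fix a radial cutoff $\beta$ supported in $|y|<r_0$ and equal to $1$ near $0$. For $\varphi\in L^2(\mathbb R\times\mathbb R^n)$ with bounded support in $s$, define a function on $M$ by
$$I_F\varphi=h^{-n/4}\sum_{\Gamma_F(s,y)=\,\cdot}\beta(y)\,e^{is/h}\varphi(s,y/\sqrt h).$$
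We have $\|I_F\varphi\|\le C\|\varphi\|$, where $C$ depends only on the length of the $s$-support.

Let $K(s)$ be the curvature matrix in the Jacobi equation $J''+KJ=0$. Put
$$\mathcal L=-i\partial_s+P(s),\qquad P(s)=\tfrac12\big(|D_z|^2+\langle K(s)z,z\rangle\big).$$
The solutions of $\mathcal Lw=0$ are $w(s)=\mathcal U(s)w(0)$, where $\mathcal U(s)$ is unitary on $L^2(\mathbb R^n)$ and preserves Schwartz space.

If $\gamma$ is closed of length $L$, then $F(L)=F\cdot O$ for some $O\in O(n)$. The **monodromy** is $\mathcal M=R_O\,\mathcal U(L)$, where $R_Of=f\circ O^{-1}$. When $\gamma$ is stable, $\mathcal M$ has an orthonormal eigenbasis $\psi_q$, $q\in\mathbb N^n$, consisting of polynomials times a Gaussian $\psi_0$ (Lemma 3.1). The eigenvalues are $e^{-i\theta_q}$ with $\theta_q=\theta_0+q\cdot\alpha$. The classical beams of [BB, R] are, to leading order,
$$\Phi_{kq}=L^{-1/2}I_F\big(1_{[0,L]}\,\mathcal U(s)\psi_q\big),\qquad h^{-1}=(2\pi k+\theta_q)/L .$$

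For resonant geodesics we must allow superpositions, and geodesics that only nearly close.

**Definition.** Let $F_j$ converge to a frame on a stable closed geodesic of length $L$. A narrow sequence $v_j$ is a **Gaussian beam along $F_j$** if, for some integer $p\ge1$ and $T=pL$:

- the orbit under $F_j$ returns to within $O(\lambda_j^{-1/2})$ of its initial point at a time tending to $T$;
- $v_j=I_{F_j}(1_{[0,T]}w)+o(1)$ in $L^2$, where $\mathcal Lw=0$;
- $w(0)$ is a phase space translate of a nonzero $L^2$ sum of functions $\psi_q$ with a common value of $e^{-ip\theta_q}$.

**Theorem 0.2.** *Let $u_j$ be narrow and suppose $H_{u_j}(\zeta_j)\ge c>0$. Along a subsequence, $u_j=v_j+r_j$, where $v_j$ is a Gaussian beam along frames over $\zeta_j$ and $\langle v_j,r_j\rangle\to0$. Moreover $H_{r_j}(\zeta'_j)\to0$ whenever $\zeta_j'$ is within $O(\lambda_j^{-1/2})$ of the arc $\{G^s\zeta_j:0\le s\le T\}$.*

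*If the limiting geodesic is non-resonant, then $v_j=a\,\Phi_{k_jq}+o(1)$ for a fixed $q$ and a fixed $a\ne0$.*

Let $\|u\|_{KN}$ be the supremum of the $L^2$ norms of $u$ over the $\lambda^{-1/2}$-neighborhoods of unit geodesic segments.

**Theorem 0.3.** *For a narrow sequence the following are equivalent:*

1. $\sup H_{u_j}\to0$;
2. $\|u_j\|_{KN}\to0$;
3. $\|u_j\|_{L^p(M)}=o\big(\lambda_j^{\frac n2(\frac12-\frac1p)}\big)$ *for one, or for all, $p$ with* $2<p<\frac{2(m+1)}{m-1}$.

*They hold for every narrow sequence if and only if $(M,g)$ has no stable closed geodesic. With (1) omitted, the theorem holds for $C^\infty$ metrics.*

We turn to exact eigenfunctions. Let $d_\gamma$ be the distance in $M$ to a closed geodesic $\gamma$. Call a smooth function $f\ge0$ **admissible** if $f\le Cd_\gamma^4$ and if, outside each neighborhood of the finitely many self-intersection points, $f\ge cd_\gamma^4$ for some $c>0$.

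Fix a small Grauert tube of a reference metric. Let $\mathcal G$ be the space of metrics that extend holomorphically to it and continuously to its closure, with the sup norm.

**Theorem 0.4.** *(a) Let $\gamma$ be a non-resonant closed geodesic of a smooth metric $g$, and let $f$ be admissible. For almost every $t\in[0,1]$ and all sufficiently large $k$, the metric $g_t=e^{-2tf}g$ has two orthonormal eigenfunctions of the form*
$$\sqrt2\,\mathrm{Re}\,(e^{i\vartheta}\Phi_{k0})+o(1)\quad\text{in }L^2 .$$
*If $g$ is analytic, then $f$ may be chosen analytic, and these eigenfunctions attain (0.1).*

*(b) For $g$ in a residual subset of $\mathcal G$, some sequence of eigenfunctions attains (0.1) if and only if $g$ has a stable closed geodesic.*

The equivalence in (b) does not hold for all metrics.

**Theorem 0.5.** *There is a closed analytic $3$-manifold with a stable closed geodesic for which $1\notin\operatorname{spec}S_\gamma$, on which all normalized eigenfunctions satisfy $\sup H_u\le C\lambda^{-1/2}$. There is a closed analytic $5$-manifold with a stable closed geodesic for which $\pm1\notin\operatorname{spec}S_\gamma$, on which they satisfy $\sup H_u\le C_\epsilon\lambda^{-1+\epsilon}$.*

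### 0.2. Outline of the proofs

We rescale $u_j$ by $\sqrt h$ transversally to the geodesic issued from $\zeta_j$ and take a weak limit $w$, the *profile*. It solves $\mathcal Lw=0$ and determines the limit of $H_{u_j}(\zeta_j)$.

Each strand of the geodesic carries mass $\|w(0)\|^2$ per unit length. So if $w\neq0$, the geodesic must return to itself at scale $\sqrt h$. Then $w(0)$ is an eigenvector of a quantized affine symplectic map, and this forces stability.

For Theorem 0.4 we use profiles to show that, as $t$ varies, only a Gaussian beam can keep its eigenvalue close to the quasi-eigenvalue.

### 0.3. Related problems and results

Chang–Rabinowitz [CR] and Paoletti [P] developed the scaling asymptotics behind [Z], and [CR] obtained the universal $L^p(\partial M_\tau)$ bounds.

In the real domain, Sogge [S] showed on surfaces that maximal concentration on a fixed geodesic requires it to be closed, and suggested that it must be stable. Blair–Sogge [BS] proved the implication (2)⇒(3), which we quote. Blair [Bl] obtains quantitative decay of microlocal Kakeya–Nikodym norms under uniform expansion hypotheses on $dG^s$. He notes the expectation that the $L^p$ bounds are not saturated in the absence of elliptic closed geodesics. Theorem 0.3 proves this and identifies the exact condition, but it gives no rate.

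Arnol'd [A] showed that quasimodes need not be close to modes, and Toth–Zelditch [TZ] asked whether an elliptic closed geodesic forces eigenfunction growth. Adapting Hassell's variation of parameters [H], Colin de Verdière [CdV] found eigenfunctions concentrating on $\gamma$ for almost every member of a conformal family of surfaces. He left open whether they are close to the beams. Theorem 0.4(a) proves that they are, in every dimension, for the families considered here. Our count of eigenvalue crossings follows [H, CdV] and Li–Zworski [LZ].

The operator $\mathcal L$ and the formal series of §6.1 come from [BB, R]. Extracting weak limits is the method of concentration compactness (cf. [Ge]). Counting mass on non-returning tubes is in the spirit of [S, CG].

One question remains open. The geodesics of Theorem 0.5 are resonant, and we do not know whether a non-resonant closed geodesic produces extremal eigenfunctions for *every* metric.

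## 1. Examples

### 1.1. Manifolds without conjugate points

Let $Y$ be the Jacobi matrix with $Y(0)=0$ and $Y'(0)=I$ along a geodesic without conjugate points. Then $\int_1^\infty(Y^tY)^{-1}ds$ converges [Gr], so $Y$ is unbounded. Such a geodesic is not stable. Hence (1)–(3) of Theorem 0.3 hold on all manifolds without conjugate points, a case left out of [Z].

### 1.2. Proof of Theorem 0.5

Let $d\in\{1,2\}$ and $a,b>0$. On the torus with coordinates $x\in(\mathbb R/2\pi\mathbb Z)^d$, $\theta\in(\mathbb R/2\pi a^{-1}\mathbb Z)^d$ and $\sigma\in\mathbb R/2\pi\mathbb Z$, take
$$g=|dx|^2+|d\theta|^2+b^{-2}\Big(d\sigma+\sum\sin x_i\,d\theta_i\Big)^2 .$$
On functions $e^{i(ak\cdot\theta+l\sigma)}w(x)$, the Laplacian acts as
$$|D_x|^2+\sum(ak_i-l\sin x_i)^2+b^2l^2 .$$
Its eigenvalues are $e_{klj}(a)+b^2l^2$, where $e_{klj}$ is real analytic in $a$ [K]. Also $e_{klj}(a)=a^2|k|^2+O(a)$ as $a\to\infty$. So branches with different $|k|$ meet at only countably many $a$. Fix $a$ outside all these sets.

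Next fix $b$ so that $b^2$ is irrational and no eigenvalues with different $l^2$ coincide. This again excludes only countably many values.

Now $|k|$ and $|l|$ are constant on each eigenspace. The number $N_\lambda$ of weights $(k,l)$ in an eigenspace is therefore at most $4$ if $d=1$. It is $O(\lambda^\epsilon)$ if $d=2$, by the divisor bound.

By Cauchy–Schwarz, a normalized eigenfunction satisfies $|u|^2\le N_\lambda\rho(x)$ with $\int\rho\,dx\le C$. Insert this in the pointwise bound (2.6) and integrate the Gaussian in the $d+1$ variables $(\theta,\sigma)$. This gives
$$\sup H_u\le CN_\lambda\lambda^{-d/2}.$$

Let $J=-1$ if $d=1$, and let $J$ be rotation by $\pi/2$ if $d=2$. The isometry $(x,\theta,\sigma)\mapsto(Jx,J\theta,\sigma+\pi/d)$ generates a free action of $\mathbb Z/2d$. Let $M$ be the quotient. Its eigenfunctions lift to the torus, so they obey the same bound.

Since $\partial_\sigma$ is a Killing field of constant length, $\{x=\theta=0\}$ is a closed geodesic of $M$. Its length is $L=\pi/(db)$. Let $\xi,\eta$ be dual to $x,\theta$. The linearized flow has Hamiltonian $\frac12(|\xi|^2+|\eta-x/b|^2)$. It fixes $(\eta,\theta-b\xi)$ and rotates $(\xi,\eta-x/b)$ with angular velocity $1/b$.

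The Poincaré map is the time $L$ map composed with $J^{-1}$, and these two maps commute. So it is power bounded. Its eigenvalues are $\nu$ and $\nu e^{\pm i\pi/(db^2)}$ with $\nu\in\operatorname{spec}J$. None equals $1$, and for $d=2$ none equals $-1$. ∎

## 2. Grauert tubes and Fermi coordinates

### 2.1. Analytic continuation of the heat kernel

We quote two results, both valid for small $\tau$. The first is Boutet de Monvel's theorem [Bo, L]. It implies that, for $u$ with spectrum in $[\lambda-1,\lambda+1]$,
$$\|u^{\mathbb C}\|^2_{L^2(\partial M_\tau)}\asymp\lambda^{-n/2}e^{2\tau\lambda}\|u\|^2.\tag{2.1}$$

The second is due to Golse–Leichtnam–Stenzel [GLS, Theorems 0.1 and 0.3]; see also [GT]. The heat kernel $E$ extends holomorphically in its first variable. There are $\delta,c>0$ such that, for $\zeta=(x,e)\in\partial M_\tau$ and $0<t<1$,
$$E(t,\zeta,x')=1_{\{d(x,x')<\delta\}}(4\pi t)^{-m/2}e^{-r^2(\zeta,x')/4t}\big(a_0(\zeta,x')+O(t)\big)+O(e^{-c/t}).\tag{2.2}$$
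Here $r^2$ and $a_0\ne0$ are the holomorphic extensions of the squared distance and of the leading heat coefficient.

Let $F$ lie over $\zeta$. For real $s_0$,
$$r^2\big(\gamma(s_0),\Gamma_F(s,y)\big)=(s-s_0)^2+\langle Q(s_0,s)y,y\rangle+O(|y|^3),\qquad Q(0,0)=I.$$
Continue this to $s_0=-i\tau$ and put $Q=Q(-i\tau,0)=I+O(\tau)$. Then
$$r^2(\zeta,\Gamma_F(s,y))=(s+i\tau)^2+\langle Qy,y\rangle+O\big((|s|+|y|)^3\big).\tag{2.3}$$
For small $\tau$ we have $\operatorname{Re}Q>0$, and $\operatorname{Re}r^2(\zeta,x')\ge-\tau^2+c\,d(x,x')^2$ when $d(x,x')<\delta$. Define
$$\overline{\Omega_F(z)}=(2\pi\tau)^{-n/2}a_0(\zeta,x)\,e^{-\langle Qz,z\rangle/2\tau},\qquad\kappa(\zeta)=\|\Omega_F\|^2_{L^2(\mathbb R^n)}.\tag{2.4}$$

Let $G_h(s)=(2\pi\tau h)^{-1/2}e^{-s^2/2\tau h}$. Exponentially small tails in $s$ will be cut off without comment. Take $t=\tau h/2$ in (2.2) and use (2.3). The relative errors are $O(\sqrt h)$ on a Gaussian of $L^2$ norm $O(h^{-1/4})$, so
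$$h^{n/4}e^{-\tau/2h}E(\tau h/2,\zeta,\cdot)=\overline{I_F(G_h\Omega_F)}+O_{L^2}(h^{1/4}).\tag{2.5}$$

A normalized eigenfunction satisfies $u^{\mathbb C}(\zeta)=e^{\tau/2h}\int E(\tau h/2,\zeta,\cdot)\,u$. Hence (2.2) and Cauchy–Schwarz give
$$H_u(\zeta)\le C\lambda^{1/2}\int_Me^{-c\lambda d(x,x')^2}|u(x')|^2dx'+O(\lambda^{-\infty}).\tag{2.6}$$

### 2.2. The operators $I_F$

In Fermi coordinates,
$$g^{00}=1+\langle Ky,y\rangle+O(|y|^3),\qquad g^{ab}=\delta^{ab}+O(|y|^2),$$
and the first order coefficients of $\Delta$ are $O(|y|)$. Substitute $y=\sqrt hz$. For $\varphi$ smooth, compactly supported in $s$ and Schwartz in $z$, this gives
$$h(\Delta-h^{-2})I_F\varphi=I_F\big((2\mathcal L-h\partial_s^2+\sqrt h\,\mathcal R)\varphi\big)+O(h^\infty).\tag{2.7}$$
Here $\mathcal R$ has order two in $(\sqrt h\,\partial_s,\partial_z)$ and has coefficients $O(\langle z\rangle^3)$. We also have the exact identities
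$$I_F(\varphi(\cdot-t))=e^{it/h}I_{F(t)}\varphi,\qquad I_{F\cdot O}\,\varphi=I_F(R_O\varphi).\tag{2.8}$$

Let $W(a,b)f(z)=e^{ib\cdot(z-a/2)}f(z-a)$ be the phase space translations. From now on, sequences are indexed by $h\to0$, and $F_h\to F$ are frames over $\zeta_h\to\zeta$.

**Lemma 2.1.** *Suppose $d(F_h,F_h')=O(\sqrt h)$. Along a subsequence there is a continuous family $V(s)=e^{ic(s)}W(a(s),b(s))$ such that, for all $\varphi$,*
$$\|I_{F'_h}\varphi-I_{F_h}(V\varphi)\|\to0.$$
*Every value of $(a(0),b(0))$ occurs for some choice of $F'_h$.*

*Proof.* By density we may take $\varphi\in C_c^\infty$. Let $Z$ be coordinates of $F'$ centered at $F$. Write the branch of $\Gamma_{F'}^{-1}\Gamma_F$ near the identity as $(s+A,\,y+B)$. The functions $A,B$ are smooth in $(F,Z,s,y)$ and vanish at $Z=0$.

At $Z=0$, $y=0$, the derivative $-\partial_ZA$ is the tangential part of the Jacobi field of a variation through unit speed geodesics. So it is independent of $s$.

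Pass to a subsequence on which $Z/\sqrt h$ and $e^{iA(0,0)/h}$ converge. By Taylor's formula, locally uniformly,
$$h^{-1/2}B(s,\sqrt hz)\to-a(s),\qquad h^{-1}\big(A(s,\sqrt hz)-A(0,0)\big)\to c_1(s)+b(s)\cdot z .$$
Substituting in $e^{i(s+A)/h}\varphi(s+A,z+B/\sqrt h)$ proves the first claim.

Now base $F_h'$ at $\Gamma_{F_h}(0,\sqrt h\,a^0)$, with $e_0'=\partial_s+\sqrt h\,b^0\cdot\partial_y+O(h)$. Then $a(0)=a^0$. Since $ds'$ is dual to $e_0'$ at the base point, $b(0)=b^0$. ∎

Define the **return time** of the sequence $\zeta_h$ by
$$T=\sup\Big\{t\ge r_0:\ h^{-1/2}\min_{r_0\le s\le t}d(G^s\zeta_h,\zeta_h)\to\infty\Big\}\in(0,\infty].$$
Suppose $T<\infty$. For each $t>T$, a subsequence returns to within $O(\sqrt h)$ at times tending to a period of $\zeta$ in $[T,t]$. Periods are discrete. Hence $\zeta$ is periodic, of prime period $L$ say, and along a subsequence
$$d(G^{t_h}\zeta_h,\zeta_h)=O(\sqrt h),\qquad t_h\to T=pL .\tag{2.9}$$

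**Lemma 2.2.** *If $\varphi$ is supported in a bounded $s$-interval of length at most $T$, then $\|I_{F_h}\varphi\|\to\|\varphi\|$.*

*Proof.* By density, let $\varphi$ be smooth and supported in $J\times\{|z|\le R\}$, where $J$ is compact and $|J|<T$. The Jacobian of $\Gamma_{F_h}$ tends to $1$ on the rescaled support, so we need only control self-overlaps.

Let $B_h$ be the set of $s\in J$ such that $d(\gamma_h(s),\gamma_h(s'))\le2R\sqrt h$ for some $s'\in J$ with $|s-s'|\ge r_0$. It suffices to show $|B_h|\to0$.

For such a pair, $\dot\gamma_h(s)$ is at distance at least $\delta_h$ from $\pm\dot\gamma_h(s')$, where $\delta_h/\sqrt h\to\infty$. For the plus sign this follows from the definition of $T$. For the minus sign it follows by compactness, because a geodesic never retraces itself.

Use Fermi coordinates about the strand through $s'$. The strand through $s$ has a normal component $y$ satisfying
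$$|y(s)|\le2R\sqrt h,\qquad|\dot y(s)|\ge c\delta_h,\qquad|\ddot y|\le C(|y|+|\dot y|).$$
Hence $|y(s+t)|\ge c'\delta_h|t|-C\sqrt h$ for $|t|\le r_1$, with $r_1$ fixed. Covering $J\times J$ by squares of side $r_1$ gives $|B_h|=O(\sqrt h/\delta_h)\to0$. ∎

## 3. The linear model

The propagator of a quadratic Hamiltonian intertwines phase space translations according to the classical flow [F, Chapter 4]. Thus
$$\mathcal MW(X)\mathcal M^{-1}=W(S_\gamma X),\qquad\mathcal M^p=R_{O^p}\,\mathcal U(pL).$$

**Lemma 3.1.** *Let $S$ be symplectic, and let $\mathcal N$ be unitary with $\mathcal NW(X)\mathcal N^{-1}=W(SX)$.*

*(i) If $S$ is power bounded, then $\mathcal N$ has an orthonormal eigenbasis $\psi_q$ of polynomials times a Gaussian, with eigenvalues $e^{-i(\theta_0+q\cdot\alpha)}$.*

*(ii) If $W(B)\mathcal N$ has an eigenvector $w\in L^2$ for some $B$, then $S$ is power bounded, and $w$ is a phase space translate of an eigenvector of $\mathcal N$.*

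*Proof.* (i) $S$ lies in a compact subgroup, so it is symplectically conjugate to a product of planar rotations. By irreducibility of $W$, the operator $\mathcal N$ is then, up to a phase, a metaplectic conjugate of $\exp(-\frac i2\sum\alpha_j(D_j^2+z_j^2))$.

(ii) The function $A(X)=|\langle W(X)w,w\rangle|$ is continuous, tends to $0$ at infinity, and satisfies $A(SX)=A(X)$. Thus $S$ preserves the bounded neighborhood $\{A>A(0)/2\}$ of the origin, and so $S$ is power bounded.

Write $B=B^0+(I-S)C$ with $SB^0=B^0$. Up to a phase,
$$(W(B)\mathcal N)^k=W\big(kB^0+(I-S^k)C\big)\,\mathcal N^k .$$
By (i), the set $\{\mathcal N^kw\}$ is relatively compact. If $B^0\neq0$, then $\langle(W(B)\mathcal N)^kw,w\rangle\to0$, which is impossible for an eigenvector. So $B^0=0$, and $W(B)\mathcal N$ equals $W(C)\mathcal NW(C)^{-1}$ up to a phase. ∎

## 4. Profiles

Let $u_h$ be bounded in $L^2$ with $\|h(\Delta-h^{-2})u_h\|\to0$. Narrow sequences have this property. Along a subsequence there is $w\in L^2_{loc}(\mathbb R;L^2(\mathbb R^n))$ such that
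$$\langle u_h,I_{F_h}\varphi\rangle\to\langle w,\varphi\rangle\quad\text{for all }\varphi.$$
We call $w$ the **profile** of $u_h$ along $F_h$.

By (2.7), $\langle w,\mathcal L\varphi\rangle=0$. Taking $\varphi=\chi(s)\,\mathcal U(s)f$ with $f$ Schwartz shows that $w(s)=\mathcal U(s)w(0)$. Testing against $1_{[0,t]}w$ for $t<T$ and using Lemma 2.2 gives
$$T\,\|w(0)\|^2\le\liminf\|u_h\|^2.\tag{4.1}$$
In particular, $w=0$ if $T=\infty$.

**Proposition 4.1.** *If $u_h$ is narrow with profile $w$, then*
$$h^{n/4}e^{-\tau/h}u_h^{\mathbb C}(\zeta_h)\to\langle w(0),\Omega_F\rangle .$$

*Proof.* The sequence $\tilde u_h=e^{\tau h(\Delta-h^{-2})/2}u_h$ is narrow and equals $u_h+o(1)$. It satisfies
$$u_h^{\mathbb C}(\zeta_h)=e^{\tau/2h}\int E(\tau h/2,\zeta_h,\cdot)\,\tilde u_h .$$
By (2.5), the quantity to be computed is $\langle\tilde u_h,I_{F_h}(G_h\Omega)\rangle+o(1)$, where $\Omega=\Omega_{F_h}$.

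Choose $\chi\in C_c^\infty(-\epsilon,\epsilon)$ with $\chi\geq0$ and $\int\chi=1$. Put $B_h(s)=\int_{-\infty}^s(G_h-\chi)$. Then
$$\|B_h\|_{L^2}\le\sqrt{2\epsilon}+o(1),\qquad\|\sqrt hB_h'\|_{L^2}+\|hB_h''\|_{L^2}\to0 .$$
So (2.7) gives
$$h(\Delta-h^{-2})I_{F_h}(B_h\Omega)=I_{F_h}\big(-2i(G_h-\chi)\Omega+2B_hP\Omega\big)+o(1).$$
Pairing with $\tilde u_h$ yields $|\langle\tilde u_h,I_{F_h}((G_h-\chi)\Omega)\rangle|\le C\sqrt\epsilon+o(1)$.

Finally, $\langle\tilde u_h,I_{F_h}(\chi\Omega)\rangle\to\int\chi(s)\langle w(s),\Omega_F\rangle\,ds$. Let $\epsilon\to0$. ∎

**Lemma 4.2.** *Let $T<\infty$ and $\mathcal Lw=0$. Suppose that, for every bounded, compactly supported $\chi$,*
$$\|I_{F_h}(\chi(\cdot-T)w)-I_{F_h}(\chi w)\|\to0.\tag{4.2}$$
*Then there is a narrow sequence $v_h=I_{F_h}(1_{[0,T]}w)+o(1)$. It has profile $w$, and $\|v_h\|^2\to T\|w(0)\|^2$.*

*Proof.* By (4.2), $I_{F_h}(\chi w)$ depends, modulo $o(1)$, only on $\sum_k\chi(\cdot+kT)$. Choose $\chi\in C_c^\infty$ for which this sum is $1$. Then
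$$I_{F_h}(\chi w)=I_{F_h}(1_{[0,T]}w)+o(1),\qquad I_{F_h}(\chi'w)=o(1).$$
Let $w_\epsilon$ be a solution with Schwartz data within $\epsilon$ of $w(0)$. By (2.7),
$$\|h(\Delta-h^{-2})I_{F_h}(\chi w_\epsilon)\|=2\|I_{F_h}(\chi'w_\epsilon)\|+o(1)\le C\epsilon+o(1).$$
Hence, for each $\delta>0$, the part of $I_{F_h}(\chi w)$ with spectrum outside $[\lambda-\delta,\lambda+\delta]$ tends to $0$. Let $v_h$ be the spectral projection of $I_{F_h}(\chi w)$ to such a window, with $\delta\to0$ slowly. The last two claims follow from Lemma 2.2 and polarization. ∎

The next lemma shows that profiles detect all the mass in a tube. Its thin shell estimate is of Agmon–Hörmander type [AH].

**Lemma 4.3.** *Suppose $u_h$ and $\overline{u_h}$ both have profile $0$ along $F_h$. Then, for every $R$, the $L^2$ norm of $u_h$ on $\Gamma_{F_h}(\{|s|\le R,\ |y|\le R\sqrt h\})$ tends to $0$.*

*Proof.* Take $N>R$ and put
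$$f(s,z)=h^{n/4}\chi_1(s)\,\chi_2(z/N)\,u_h(\Gamma_{F_h}(s,\sqrt hz)),$$
where the cutoffs equal $1$ on $|s|\le R$ and $|z|\le N$. Then $\|f\|\le C$, independently of $N$.

Ellipticity gives $h\|u_h\|_{H^1}+h^2\|u_h\|_{H^2}\le C$. On the support of $f$, the second order coefficients of $\Delta$ differ from the flat ones by $O(N^2h)$, and the first order coefficients are $O(N\sqrt h)$. Commuting with the cutoffs therefore gives
$$p(D)f=A+\operatorname{div}_zB,\qquad\|A\|\le C_N,\qquad\|B\|\le C/N,$$
where $p(\sigma,\eta)=h\sigma^2-h^{-1}+|\eta|^2$. Split $\hat f$ into three regions, depending on parameters $\epsilon$ and $\Lambda$.

*The region $|p|\ge\max(\epsilon|\eta|,\Lambda)$.* This part has norm at most $C_N/\Lambda+C/(N\epsilon)$.

*The region $|p|<\epsilon|\eta|$.* For each $\sigma$, this is a spherical shell in $\eta$ of thickness at most $\epsilon$. Divide it according to which $|\eta_i|$ is largest. Each line in the $i$th direction meets the $i$th piece in measure $O(\epsilon)$. By Cauchy–Schwarz in $\eta_i$ and Plancherel in the other variables, this part has norm $O(\sqrt{R\epsilon})$ on $\{|z|\le R\}$.

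*The region $\epsilon|\eta|\le|p|<\Lambda$.* Here $\eta$ and $|\sigma|-h^{-1}$ are bounded. The functions $e^{\mp is/h}f$ have fixed compact support and tend weakly to $0$. So their Fourier transforms tend to $0$ boundedly and pointwise, and this part tends to $0$ in $L^2$.

Now let $h\to0$, $\Lambda\to\infty$, $N\to\infty$ and $\epsilon\to0$, in that order. ∎

## 5. Proof of Theorems 0.1–0.3

### 5.1. Structure of a nonzero profile

Let $u_h$ be narrow with profile $w\ne0$. By (4.1), $T<\infty$, so we may assume (2.9). Write $F_h(t_h)=F'_h\cdot O_h$, with $d(F_h',F_h)=O(\sqrt h)$ and $O_h\to O^p$. Pass to a subsequence on which $e^{it_h/h}$ converges, and absorb its limit into $V$. Then (2.8) and Lemma 2.1 give
$$I_{F_h}(\varphi(\cdot-T))=I_{F_h}(VR_{O^p}\varphi)+o(1).\tag{5.1}$$
Pairing with $u_h$ gives $V(s)R_{O^p}w(s+T)=w(s)$. At $s=0$ this reads
$$V(0)\,\mathcal M^pw(0)=w(0).$$
By Lemma 3.1(ii), $S_\gamma^p$ is power bounded, so **$\gamma$ is stable**. Moreover, $w(0)$ is a translate of an eigenvector of $\mathcal M^p$.

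Taking $\varphi=\chi\,w(\cdot+T)$ in (5.1) gives (4.2). So Lemma 4.2 produces a Gaussian beam $v_h$ with profile $w$. The remainder $r_h=u_h-v_h$ is narrow and has profile $0$. In particular $\langle r_h,v_h\rangle\to0$.

### 5.2. Proof of Theorem 0.2

Choose convergent frames over the given points. By Proposition 4.1 the profile is nonzero, so §5.1 applies.

By (2.8) and Lemma 2.1, $r_h$ has profile $0$ along any frames within $O(\sqrt h)$ of $F_h(s_h)$, for bounded $s_h$. Proposition 4.1 then gives $H_{r_h}(\zeta_h')\to0$.

Suppose $\gamma$ is non-resonant. Then $S_\gamma^p-I$ is invertible, so (2.9) forces $\zeta_h$ to be within $O(\sqrt h)$ of $\gamma$. Hence $T=L$. By Lemma 2.1 and (2.8), we may replace $F_h$ by the constant frame $F$.

For this frame, (2.8) gives
$$\mathcal Mw(0)=\lim e^{-iL/h}\,w(0).\tag{5.2}$$
The eigenvalues of $\mathcal M$ are simple. So $w(0)$ is a multiple of a single $\psi_q$, and $L/h\to\theta_q$ modulo $2\pi$. ∎

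### 5.3. Proof of Theorem 0.1

Along any subsequence with a profile, Proposition 4.1 gives $\lim H_{u_h}(\zeta_h)\le\|w(0)\|^2$. By §5.1, this vanishes unless $\zeta$ lies on a stable closed geodesic $\gamma$.

In that case, let $a\in C_c^\infty(T^*M)$ equal $1$ near $\gamma$. Then $\operatorname{Op}_h(a)v_h=v_h+o(1)$, since this holds for $I_{F_h}\varphi$ with $\varphi\in C_c^\infty$. Hence
$$\lim\|v_h\|^2=\lim\langle\operatorname{Op}_h(a)^*u_h,v_h\rangle\le\Big(\int|a|^2d\mu\Big)^{1/2}\lim\|v_h\|.$$
Shrinking the support of $a$ gives $pL\|w(0)\|^2\le\mu(\gamma)$, as claimed. The bound on the supremum follows by taking maximizing points and passing to subsequences.

For sharpness we use the following construction. Let $\gamma$ be any stable closed geodesic, and suppose $\mathcal Mw(0)=e^{-i\theta}w(0)$. Take $F_h=F$ and $h^{-1}=(2\pi k+\theta)/L$. Then (4.2) holds exactly, by (2.8). So Lemma 4.2 yields a narrow sequence with profile $w$.

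On the round sphere $\mathcal M$ is a scalar, so we may take $w(0)=\Omega_F/\sqrt{2\pi\kappa}$. Shrinking windows eventually contain a single eigenvalue. We obtain eigenfunctions with $\|v_h\|\to1$ and $H_{v_h}(\zeta)\to1/2\pi$. ∎

### 5.4. Proof of Theorem 0.3

We show that (1) and (2) are each equivalent to the following statement:

(P) Every profile of every subsequence vanishes.

Proposition 4.1 gives (P)⇒(1). Conversely, let $w\neq0$ be a profile. The translates of a Gaussian are total in $L^2$, so $\langle w(0),W(X)\Omega_F\rangle\ne0$ for some $X$. Lemma 2.1 and Proposition 4.1 then give points $\zeta_h'$ with $H_{u_h}(\zeta'_h)\not\to0$.

For $\varphi\in C_c^\infty$, the support of $I_{F_h}\varphi$ is covered by a bounded number of $\sqrt h$-tubes. So (2)⇒(P). Profiles of $\overline{u_h}$ are conjugates of profiles of $u_h$ along reversed frames, with $s$ reversed. So Lemma 4.3 gives (P)⇒(2).

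Hölder's inequality on a tube gives (3)⇒(2). For the converse, Blair–Sogge [BS] prove that normalized functions in a unit spectral window satisfy
$$\|u\|_p\le C\lambda^{\frac n2(\frac12-\frac1p)}\|u\|_{KN}^{\frac{2(m+1)}{p(m-1)}-1},\qquad\tfrac{2(m+2)}m<p<\tfrac{2(m+1)}{m-1}.$$
Interpolation with $L^2$ covers the remaining $p$.

Finally, by §5.1 and the construction in §5.3, a narrow sequence with nonzero profile exists exactly when there is a stable closed geodesic. Analyticity was used only for (1). ∎

## 6. Extremals: proof of Theorem 0.4(a)

Suppose first that $g$ is analytic. The image of $\gamma$ is locally a finite union of analytic arcs, and the product of their ideal sheaves is coherent. By Cartan's Theorem A [Ca], this product has finitely many global generators $f_i$. Then $f=(\sum f_i^2)^2$ is analytic and admissible.

Now let $f$ be any admissible function. By conformal covariance of the Yamabe operator, multiplication by $e^{-mtf/2}$ makes $\Delta_{g_t}$ unitarily equivalent to the following operator on $L^2(M,g)$:
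$$A_t=e^{tf}\Delta e^{tf}+W_t .$$
Here $W_t$ is a smooth real potential, analytic in $t$ and built from two derivatives of $tf$. Thus
$$\dot A_t=fA_t+A_tf+Y_t,\tag{6.1}$$
where $Y_t$ is multiplication by a uniformly bounded function.

Since $f=O(d_\gamma^4)$, formula (2.7) holds along $\gamma$ for $A_t$, uniformly in $t\in[0,1]$. The same is therefore true of the construction of profiles along $\gamma$, of (5.2), and of Lemma 4.3.

Throughout, $h^{-1}=(2\pi k+\theta_0)/L$ and $\omega=h^N$, where $N\geq m+3$ is fixed.

### 6.1. Quasimodes

Taylor expansion of the coefficients of $h(A_t-h^{-2})$ extends (2.7) to a formal series $2\mathcal L+\sum_{j\ge1}h^{j/2}\mathcal L_j(t)$. The coefficients of $\mathcal L_j$ are polynomial in $z$ and smooth in $(s,t)$. The operator $\mathcal L_1$ does not depend on $t$.

These operators preserve the space of finite sums
$$\sum_qc_q(s)\,\mathcal U(s)\psi_q,\qquad c_q\in C^\infty,\quad c_q(s+L)=e^{iq\cdot\alpha}c_q(s).$$
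Indeed, $z$, $\partial_z$ and $\partial_s$ preserve finite sums of this form. The condition on $c_q$ says that $e^{is/h}$ times the sum descends to the normal bundle of $\gamma$, where $A_t$ acts.

On this space $\mathcal L$ acts by $c_q\mapsto-ic_q'$. By non-resonance this is invertible for $q\ne0$. For $q=0$ its kernel and cokernel are the constants.

So, starting from $w_0=\mathcal U(s)\psi_0$, we can solve
$$\Big(2\mathcal L+\sum_{j\geq1} h^{j/2}(\mathcal L_j-e_j)\Big)\sum_{j\geq 0} h^{j/2}w_j=0$$
recursively, smoothly in $t$. The number $e_1$ is independent of $t$. The $e_j$ are real because $A_t$ is self-adjoint.

Truncate at high order and apply $L^{-1/2}I_F1_{[0,L]}$. We obtain a smooth function $v(t)=\Phi_{k0}+O(\sqrt h)$ and a real number $E(t)=h^{-2}+O(h^{-1/2})$. With $B=A_t-E(t)$, they satisfy
$$\|Bv\|+\|\partial_t(Bv)\|=O(h\omega),\qquad\|\dot v\|+|\dot E|=O(1).\tag{6.2}$$

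Let $\mathcal V_t=\operatorname{span}(v,\bar v)$. By Lemma 2.2, its proof, and the Riemann–Lebesgue lemma, $v$ and $\bar v$ are asymptotically orthonormal.

### 6.2. Coercivity

**Lemma 6.1.** *Fix $C_0$. For large $k$ and all $t\in[0,1]$, every $r\perp\mathcal V_t$ with $\|Br\|\le\|r\|$ satisfies*
$$\int f|r|^2\ge C_0h^2\|r\|^2.$$

*Proof.* Otherwise there are $t_k\to t_\infty$ and unit vectors $r_k$ as in the statement with $\int f|r_k|^2<C_0h^2$.

A defect measure of $r_k$ is invariant under the geodesic flow of $g_{t_\infty}$, so it gives no mass to any fiber. Along a subsequence, some neighborhood $Z$ of the self-intersection points therefore carries mass less than $1/4$.

Outside $Z$ we have $f\ge cd_\gamma^4$. By Chebyshev's inequality, for $R$ large, the tube $\{d_\gamma\le R\sqrt h\}$ carries mass at least $1/2$.

By Lemma 4.3, one of $r_k$, $\bar r_k$ has a nonzero profile along $F$. By (5.2) and non-resonance, this profile is a multiple of $w_0$. So $\langle r_k,v\rangle$ or $\langle r_k,\bar v\rangle$ does not tend to $0$, a contradiction. ∎

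### 6.3. Variation of the eigenvalues

By the Rellich–Kato theorem [K, Chapter VII], $A_t$ has an orthonormal eigenbasis $\phi_j(t)$ with eigenvalues $\mu_j(t)$, all analytic in $t$. Put $b_j=\mu_j-E$ and
$$\Sigma_k(t)=\sum_{j:\,|b_j(t)|\le\omega}\operatorname{dist}(\phi_j(t),\mathcal V_t)^2 .$$

**Proposition 6.2.** *For large $k$, $\int_0^1\Sigma_k(t)\,dt\le C\omega h^{-m}$.*

*Proof.* Suppose $|b_j(t)|\le\omega$. Write $\phi_j=v'+r$, with $v'\in\mathcal V_t$ and $r\perp\mathcal V_t$. Then $\|Bv'\|+\|Br\|\le C\omega$.

Extend $v'$ in $t$ with constant coefficients in the basis $v,\bar v$. Then $\dot Bv'=\partial_t(Bv')-B\dot v'$. By (6.2) and self-adjointness, $\langle\dot Bv',v'\rangle$ and $\langle\dot Bv',r\rangle$ are $O(\omega)$. With (6.1), this gives
$$\dot b_j=\langle\dot B\phi_j,\phi_j\rangle\ge2E\int f|r|^2-C_1\|r\|^2-C\omega .$$

If $\|r\|\ge\|Br\|$, apply Lemma 6.1 with $C_0=C_1+1$. Otherwise $\|r\|=O(\omega)$. In both cases,
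$$\dot b_j\ge\|r\|^2-C\omega .$$

The integral of $\dot b_j$ over $\{|b_j|\le\omega\}$ is the total change of $b_j$ truncated to $[-\omega,\omega]$. So it is at most $2\omega$. Each branch therefore contributes $O(\omega)$ to $\int\Sigma_k$.

By (6.1), $|\dot\mu_j|\le C(\mu_j+1)$. So every contributing branch has $\mu_j(0)\le Ch^{-2}$. By Weyl's law there are $O(h^{-m})$ such branches. ∎

Suppose now that $\Sigma_k(t)\le Ch$ and $k$ is large. By (6.2), at least two eigenvalues lie within $O(h\omega)$ of $E(t)$. By Bessel's inequality, at most $2+\Sigma_k(t)$ lie within $\omega$ of it. This proves:

$(*)$ *The interval $[E-\omega,E+\omega]$ contains exactly two eigenvalues of $A_t$. Both are within $O(h\omega)$ of $E$, and their spectral subspace is within $O(\sqrt h)$ of $\operatorname{span}(\Phi_{k0},\overline{\Phi_{k0}})$.*

Take $N=m+3$. By Proposition 6.2, the set $\{t:\Sigma_k(t)>h\}$ has measure $O(k^{-2})$. By Borel–Cantelli, for almost every $t$, statement $(*)$ holds for all large $k$.

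Since $A_t$ is real, the two eigenfunctions may be chosen real, and then they have the stated form. Multiplication by $e^{mtf/2}$ changes them by $o(1)$. Their Kakeya–Nikodym norms are bounded below, so in the analytic case they attain (0.1) by Theorem 0.3. ∎

## 7. Generic metrics: proof of Theorem 0.4(b)

Necessity is Theorem 0.1. For sufficiency we use two approximation facts, both obtained from the eigenfunctions $\phi_a$ of the reference metric.

- Finite sums of symmetric tensors $\phi_a\,d\phi_b\,d\phi_c$ extend to the reference tube and are dense among smooth symmetric tensors.
- Given a real analytic $f$ and a small $\epsilon>0$, there is $f'$ with $\|f-f'\|_{C^2}\le\epsilon$ and $|f'|\le\epsilon^{-C_2}$ on the reference tube, where $C_2$ is independent of $\epsilon$.

For the second fact, truncate the expansion of $f$ at frequency $C\log(1/\epsilon)$. Its coefficients decay exponentially, and the $\phi_a^{\mathbb C}$ grow at most exponentially.

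The following lemma is in the spirit of Klingenberg–Takens [KT].

**Lemma 7.1.** *A metric in $\mathcal G$ with a stable closed geodesic $\gamma$ is a limit in $\mathcal G$ of metrics with non-resonant closed geodesics converging to $\gamma$.*

*Proof.* Let $(\sigma,\eta)$ be dual to the Fermi coordinates $(s,y)$. For $g'$ near $g$, let $\mathcal P_{g'}$ be the return map to $\{s=0\}$, written in the symplectic coordinates $(y,\eta)$. Put
$$\Theta(g')=\big(\mathcal P_{g'}(0),\,d\mathcal P_{g'}(0)\big)\in\mathbb R^{2n}\times Sp(n,\mathbb R).$$

Let $q(y,\eta)$ be a polynomial of degree at most two without constant term. Vary the cometric by the quadratic form $\chi(s)\,\sigma^2q(y,\eta/\sigma)$, cut off in $y$. Here $\chi$ approximates a delta function at a point of $\gamma$ that is not a self-intersection.

With $s$ as time, the first variation of the reduced Hamiltonian is $\frac12\chi(s)q$, plus terms of order three in $(y,\eta)$. Let $\chi$ tend to the delta function. In the limit, the linear part of $q$ moves $\mathcal P(0)$ in an arbitrary direction. The quadratic part fixes $\mathcal P(0)$ and moves $d\mathcal P(0)$ in an arbitrary direction.

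So $d\Theta$ is onto. By density it is onto on a finite dimensional family in $\mathcal G$. Hence every $(0,S')$ near $(0,S_\gamma)$ is attained by a nearby metric. Choose $S'$ by perturbing the rotation angles of $S_\gamma$. ∎

Let $\mathcal E\subset\mathcal G$ be the set of metrics having a stable closed geodesic whose Poincaré map has $2n$ distinct eigenvalues. This set is open, because such a geodesic persists and simple eigenvalues stay on the unit circle. By Lemma 7.1, every metric with a stable closed geodesic lies in $\mathcal E$ or in the nowhere dense set $\partial\mathcal E$.

Cover $\mathcal E$ by countably many small open sets $\mathcal O$. On each, such a geodesic $\gamma_g$ and its Gaussian $\psi_0$ vary continuously. So there is $c=c(\mathcal O)>0$ such that, for each $g\in\mathcal O$ and large $k$, unit vectors in $\operatorname{span}(\Phi_{k0},\overline{\Phi_{k0}})$ have Kakeya–Nikodym norm greater than $2c$.

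Let $\mathcal O_\Lambda$ be the interior of the set of $g\in\mathcal O$ that have a normalized eigenfunction with $\lambda>\Lambda$ and $\|u\|_{KN}>c$. We claim that $\mathcal O_\Lambda$ is dense in $\mathcal O$.

By Lemma 7.1 it suffices to approximate a metric $g$ for which $\gamma_g$ is non-resonant. Take an analytic admissible $f$. It need not extend to the reference tube, so we also take $f'$ as above with $\epsilon=h^{m+4}$.

Fix an integer $D>C_2(m+4)+1$, and take $N=D+m+1$ in §6. By Proposition 6.2, there is $t\in[0,h^D]$ with $\Sigma_k(t)\le Ch$. So $(*)$ holds for this $t$.

The metrics $g'=e^{-2tf'}g$ tend to $g$ in $\mathcal G$ as $k\to\infty$. Let $A'$ be the operator corresponding to $g'$. Then $\|(A'-A_t)(A_t+1)^{-1}\|\le Ct\epsilon$. On the circle $|z-E|=\omega/2$, statement $(*)$ therefore gives
$$\|(A'-A_t)(A_t-z)^{-1}\|\le Ct\epsilon\,h^{-2}\omega^{-1}\le Ch .$$
Thus $A'$ has an isolated two dimensional spectral subspace within $O(\sqrt h)$ of the span of the beams.

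Unit geodesic segments of $g'$ and $g$ with the same initial data differ by $O(h^D)=o(\sqrt h)$. So every normalized eigenfunction in this subspace has $\|u\|_{KN}>3c/2$. The subspace is isolated, and hence varies continuously with the metric. It follows that $g'\in\mathcal O_\Lambda$ for large $k$, which proves the claim.

Remove from $\mathcal G$ the set $\partial\mathcal E$ and all the sets $\mathcal O\setminus\mathcal O_\Lambda$ with $\Lambda\in\mathbb N$. What remains is residual. Any remaining metric with a stable closed geodesic has a sequence of eigenfunctions whose Kakeya–Nikodym norms are bounded below. By Theorem 0.3, this sequence attains (0.1). ∎
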